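\documentclass{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{\textbf{The Exact Minimax Risk of Sparse Covariance Estimation under the Spectral Norm}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $p\times p$ covariance matrix with at most $s$ nonzero off-diagonal entries per row can be estimated from $n$ observations at the rate $s^2\log p/n$ in squared spectral norm. This rate is optimal and is attained by thresholding, but the minimax constant has not been known. We determine it for Gaussian data with bounded spectrum when $s\to\infty$, $s=p^{\sigma+o(1)}$ with $0\leq\sigma<1/2$, and $s\log p=o(n^{1/2})$. The constant is the value of an extremal problem for subharmonic functions in the plane. It equals $2$ at $\sigma=0$ and is asymptotic to $(4/\pi)(1-2\sigma)$ as $\sigma$ approaches $1/2$. Hard thresholding is asymptotically minimax when $\sigma=0$. For every $\sigma>0$, all generalized thresholding rules are strictly suboptimal, and the minimax risk is attained by a different entrywise transformation of the sample correlations.
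\end{abstract}

\textbf{keywords:} Covariance matrix; Minimax risk; Sharp constant; Sparsity; Spectral norm; Subharmonic function; Thresholding.

\section{Introduction}

Sparsity is one of the main assumptions under which a large covariance matrix can be estimated from a small sample. Thresholding the sample covariance matrix gives consistency in the spectral norm, and hence control of eigenvalues and well-separated eigenspaces, even when the dimension far exceeds the sample size \citep{Bickel2008,ElKaroui2008}. The same guarantees hold for a wide family of generalized thresholding rules \citep{Rothman2009} and for entry-dependent thresholds \citep{CaiLiu2011}. \citet{CaiZhou2012} proved a matching lower bound, so that the minimax rate in squared spectral norm is $s^2\log p/n$ for matrices with $s$ nonzero off-diagonal entries per row; \citet{CaiRenZhou2016} survey the subsequent theory. A rate does not say which threshold should be used, or whether thresholding is the right operation.

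For sparse vectors, such questions are settled by exact constants. The minimax squared error for an $s$-sparse normal mean in $\mathbb R^p$ is asymptotic to $2s\log(p/s)$, and thresholding attains it \citep{Donoho1992,Donoho1994}. The next term is known \citep{Johnstone1994}, and the constant can be attained adaptively \citep{Abramovich2006}. These results rest on a loss that adds over coordinates. The spectral norm has no such decomposition: errors of a common sign accumulate linearly along a row, whereas centred errors accumulate like a square root. To our knowledge, the minimax constant for sparse covariance matrices under this norm has not been identified at any level of sparsity.

The same contrast between bias and noise governs the estimation of functionals. For the sum of the coordinates of a sparse normal mean, \citet{Collier2017} obtained the rate $s^2\log(1+p/s^2)$. The duality between nearly indistinguishable priors and nearly unbiased estimators is also well established \citep{DonohoLiu1991,Lepski1999,CaiLow2011,Polyanskiy2019}. Our lower bound combines this duality with the row-by-row testing scheme of \citet{CaiZhou2012}. Our upper bound concerns an entrywise function of a sample correlation matrix. Such matrices have been analysed through orthogonal expansions for independent variables and spiked models \citep{Cheng2013,Deshpande2016,Fan2019}. Here the variables have an arbitrary sparse covariance and the function changes with the dimension, so a separate norm bound is needed.

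We obtain three results for Gaussian data with $s=p^{\sigma+o(1)}$. First, the minimax risk is $\{\kappa(\sigma)^2+o(1)\}s^2\log p/n$, where $\kappa(\sigma)$ solves an extremal problem for subharmonic functions. Second, $\kappa(0)^2=2$, while for $0<\sigma<1/2$ the ratio $\kappa(\sigma)^2/(1-2\sigma)$ lies in $[4/\pi,2)$ and tends to $4/\pi$ as $\sigma\to1/2$. Third, no generalized thresholding rule has a constant below $2(1-2\sigma)$. Thresholding is therefore asymptotically minimax exactly when $\sigma=0$. For polynomial sparsity, the optimal rule adds to a smooth threshold a correction whose Gaussian average is negligible at every signal value. The correction introduces almost no bias, yet it removes most of the variance contributed by the zero entries.

\section{Sparse covariance matrices and the extremal constant}

\subsection{Model and risk}

We observe an $n\times p$ matrix $X$ with independent $N_p(0,\Sigma)$ rows, and write $X_i$ for its $i$th column and $S=X^TX/n$. An unknown mean only replaces $n$ by $n-1$. For a fixed $M\geq1$, let
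\[
\mathcal G_{p,s}=\Big\{\Sigma\succeq0:\ \max_i\Sigma_{ii}\leq1,\ \ \|\Sigma\|\leq M,\ \ \max_i\#\{j\neq i:\Sigma_{ij}\neq0\}\leq s\Big\},
\]
where $\|\cdot\|$ is the spectral norm. The minimax risk is
\[
\mathcal R^*_{n,p,s}=\inf_{\widehat\Sigma}\sup_{\Sigma\in\mathcal G_{p,s}}E_\Sigma\|\widehat\Sigma-\Sigma\|^2.
\]
Throughout, $L=\log p$, limits are taken as $p\to\infty$, and $Z$ is a standard normal variable with density $\phi$ and distribution function $\Phi$.

\begin{assumption}[Sparsity and sample size]
\label{ass:regime}
For some $\sigma\in[0,1/2)$,
\[
s\to\infty,\qquad \frac{\log s}{L}\to\sigma,\qquad \frac{s^2L^2}{n}\to0.
\]
\end{assumption}

For exactly sparse matrices, the rate theorem of \citet{CaiZhou2012} assumes $s^2L^3=O(n)$ and $p\geq n^\beta$ with $\beta>1$. Every such sequence with $s\to\infty$ satisfies Assumption~\ref{ass:regime} along subsequences. We do not require $p$ to exceed $n$.

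\subsection{Entrywise rules and the extremal constant}

The constant is motivated by a scalar calculation. Suppose that a standardized entry is observed as $x+Z$ and estimated by $\psi(x+Z)$, and put $f(x)=E\psi(x+Z)$. The bias accumulated along a row is at most $s\sup_x|f(x)-x|$. The noise in that row is of smaller order if $pE\psi(Z)^2\leq s^2$ for the zero entries and $\operatorname{var}\psi(x+Z)\leq s$ for the nonzero entries. Since $f$ extends to an entire function, both requirements limit its growth in the complex plane. The next definition expresses them for the subharmonic function $L^{-1}\log|f(L^{1/2}z)|$. We write $z=\xi+i\eta$.

\begin{definition}[Extremal constant]
\label{def:kappa}
For $\sigma\in[0,1/2)$, let $\mathcal U_\sigma$ be the set of subharmonic functions $u$ on $\mathbb C$ such that
\begin{equation}
\label{eq:obstacles}
u(z)\leq\frac{|z|^2}{2}-\frac{1-2\sigma}{2},\qquad u(z)\leq\frac{\eta^2}{2}+\frac{\sigma}{2},\qquad u\leq0\ \text{ on }\mathbb R.
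\end{equation}
Define
\[
\kappa(\sigma)=\inf\{\mu>0:\ \text{some }u\in\mathcal U_\sigma\text{ satisfies }u(\xi)=0\text{ for all real }|\xi|\geq\mu\}.
\]
\end{definition}

The first constraint comes from the zero entries and the second from the nonzero entries. Where $u<0$ on the real line, the rule has almost no response to the signal. Thus $\kappa(\sigma)L^{1/2}$ is the lowest signal level above which a rule can remain nearly unbiased within its variance budget.

\section{Exact risk and its attainment}

\subsection{The minimax constant}

Our main result shows that the scalar problem determines the matrix risk.

\begin{theorem}[Exact minimax risk]
\label{thm:main}
Under Assumption~\ref{ass:regime}, for every fixed $M\geq1$,
\[
\mathcal R^*_{n,p,s}=\{\kappa(\sigma)^2+o(1)\}\frac{s^2\log p}{n}.
\]
\end{theorem}

The constant does not depend on $M$ or on the relation between $n$ and $p$. The least favourable matrices are close to the identity, with entries placed on a random bipartite graph. Each row on one side of the graph carries a hidden sign that the data cannot reveal, although it determines the sign of a row sum of size $\kappa(\sigma)s(L/n)^{1/2}$.

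\subsection{Size of the constant}

The extremal problem can be solved at one end of the sparsity range and asymptotically at the other.

\begin{theorem}[Size of the constant]
\label{thm:kappa}
We have $\kappa(0)^2=2$. For $0<\sigma<1/2$,
\begin{equation}
\label{eq:kappa-bounds}
\frac4\pi(1-2\sigma)\leq\kappa(\sigma)^2<2(1-2\sigma).
\end{equation}
Moreover, $\kappa(\sigma)\geq\{2(1-\sigma)\}^{1/2}-\sigma^{1/2}$ for $\sigma<1/3$, and
\[
\lim_{\sigma\downarrow0}\kappa(\sigma)^2=2,\qquad \lim_{\sigma\uparrow1/2}\frac{\kappa(\sigma)^2}{1-2\sigma}=\frac4\pi.
\]
\end{theorem}

Since $(1-2\sigma)L\sim\log(p/s^2)$, the minimax risk is asymptotically a multiple of $s^2\log(p/s^2)/n$. The multiplier lies between $4/\pi$ and $2$, and neither bound can be improved over the whole range.

\subsection{An optimal entrywise rule}
\label{sec:estimator}

When $\sigma=0$, the upper bound in Theorem~\ref{thm:main} follows by hard thresholding $S$ slightly above $(2L/n)^{1/2}$. For $\sigma>0$ we use the following scalar rule.

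\begin{proposition}[Corrected threshold rule]
\label{prop:rule}
Let $s=p^{\sigma+o(1)}$ with $0<\sigma<1/2$, and let $\varepsilon>0$. There are constants $\gamma\in(0,\sigma)$ and $K_0$ with the following property. For every fixed $K\geq2$ and $J\in\mathbb N$, and all large $p$, there is a real function $\psi=\psi_0+\psi_1$ such that
\begin{enumerate}
\item[(i)] $|\psi_0(y)-y|\leq\{\kappa(\sigma)+\varepsilon\}L^{1/2}$ for all $y$;
\item[(ii)] $pE\psi(Z)^2\leq s^2p^{-\gamma}$, and $E\{\psi(Z)Z^j1(|Z|\leq KL^{1/2})\}=0$ for $0\leq j\leq J$;
\item[(iii)] $\psi_1(y)^2\leq sp^{-\gamma}$ for all $y$, and $|\psi_1(y)|\leq1$ for $|y|\geq K_0L^{1/2}$;
\item[(iv)] $|E\{\psi_1(x+Z)Z^j\}|\leq p^{-\gamma}$ for all real $x$ and $0\leq j\leq J$.
\end{enumerate}
\end{proposition}

The function $\psi_0$ is essentially a smooth threshold at $\kappa(\sigma)L^{1/2}$. This level is too low to control the zero entries by itself. The correction $\psi_1$ restores that control by (ii), and by (iv) it has almost no effect on the mean at any signal.

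To define the estimator, add independent $N(0,\varepsilon)$ noise to every entry of $X$, which keeps the covariance away from singularity. Let $\widetilde S$ and $(r_{ij})$ be the sample covariance and correlation matrices of the perturbed data, and put
\begin{equation}
\label{eq:estimator}
\widehat\Sigma_{ij}=(\widetilde S_{ii}\widetilde S_{jj}/n)^{1/2}\,\psi(n^{1/2}r_{ij})\quad(i\neq j),\qquad \widehat\Sigma_{ii}=\widetilde S_{ii}-\varepsilon.
\end{equation}
Appendix~\ref{app:upper} shows that, for suitable $K$ and $J$, its risk is at most $(1+2\varepsilon)^2\{\kappa(\sigma)+3\varepsilon\}^2s^2L/n$ on $\mathcal G_{p,s}$ for all large $p$. Averaging over the added noise gives a nonrandomized estimator with no larger risk.

\section{Consequences for covariance thresholding}

Following \citet{Rothman2009}, call $\rho$ a generalized thresholding function at level $t$ if
\[
\rho(y)=0\ \ (|y|\leq t),\qquad |\rho(y)|\leq|y|,\qquad |\rho(y)-y|\leq t.
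\]
The corresponding estimator has off-diagonal entries $n^{-1/2}\rho(n^{1/2}S_{ij})$ and an arbitrary diagonal. Hard and soft thresholding are the basic examples. We allow $\rho$ and $t$ to depend on $(n,p,s)$.

\begin{corollary}[Efficiency of thresholding]
\label{cor:threshold}
Under Assumption~\ref{ass:regime}, every generalized thresholding estimator has worst-case risk at least $\{2(1-2\sigma)-o(1)\}s^2L/n$. Some estimator of this form is asymptotically minimax if and only if $\sigma=0$.
\end{corollary}

Table~\ref{tab:constants} summarizes the comparison. As $\sigma\to1/2$, even an optimally calibrated threshold loses a factor of at least $\pi/2$ in the limit. This differs from sparse vector estimation, where thresholding attains the exact constant whenever $s/p\to0$.

\begin{table}[!ht]
\centering
\begin{tabular}{lcc}
Sparsity & Minimax constant & Lower bound for thresholding\\
\hline
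$\sigma=0$ & $2$ & $2$, attained\\
$0<\sigma<1/2$ & $\kappa(\sigma)^2<2(1-2\sigma)$ & $2(1-2\sigma)$\\
$\sigma\uparrow1/2$ & $\{4/\pi+o(1)\}(1-2\sigma)$ & $2(1-2\sigma)$\\
\hline
\end{tabular}
\caption{Coefficients of $s^2\log p/n$ in the worst-case risk when $s=p^{\sigma+o(1)}$.}
\label{tab:constants}
\end{table}

\section{Discussion}

Theorem~\ref{thm:main} identifies the constant for every $\sigma<1/2$, but for $0<\sigma<1/2$ we have no closed form for $\kappa(\sigma)$. The correction $\psi_1$ is obtained from an existence theorem, and the gain over thresholding is asymptotic. We make no claim about its size in moderate dimensions. The rule also depends on $\sigma$, and we have not studied adaptation.

The assumptions have distinct roles. Divergence of $s$ makes a few unusually large errors in one row negligible. The bound on $\|\Sigma\|$ limits the number of variables that can be strongly correlated with a given one. Gaussianity supplies the smooth conditional densities against which $\psi_1$ cancels. Other constants may arise when these conditions are removed.

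\appendix

\section{Proofs for the scalar problem}

\subsection{Analytic tools}

Put $b=(1-2\sigma)/2$. The letter $C$ denotes constants that do not depend on $p$. We use four standard results.
\begin{enumerate}
\item[(T1)] \emph{Phragm\'en--Lindel\"of} \citep[Section~2.3]{Ransford1995}. Let $w$ be subharmonic in a strip of width $\ell$, with nonpositive upper limits on the boundary. If $w\leq Ce^{a|t|}$ for some $a<\pi/\ell$, where $t$ is the coordinate along the strip, then $w\leq0$.
\item[(T2)] \emph{Compactness} \citep[Theorem~4.1.9]{HormanderA}. Let $u_k$ be subharmonic on $\mathbb C$ and locally uniformly bounded above. Unless $u_k\to-\infty$ locally uniformly, a subsequence converges in $L^1_{\rm loc}$ to a subharmonic $u$, and $\limsup u_k\leq u$ everywhere along it.
\item[(T3)] \emph{The $\bar\partial$ estimate} \citep[Theorem~4.4.2]{HormanderB}. If $w$ is subharmonic on $\mathbb C$ and $\int|g|^2e^{-w}<\infty$, then $\bar\partial v=g$ has a solution with $\int|v|^2e^{-w}(1+|z|^2)^{-2}\leq\int|g|^2e^{-w}$.
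\item[(T4)] \emph{The Bargmann isometry} \citep{Bargmann1961}. If $E|\psi(Z)|^2<\infty$, then $f(x)=E\psi(x+Z)$ extends to an entire function and $E|\psi(Z)|^2=\pi^{-1}\int_{\mathbb C}|f(w)|^2e^{-|w|^2}$.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:kappa}}

\emph{Upper bounds.} Let $\mu^2=4b$ and $h(z)=\eta^2/2-(\mu-\xi)_+^2/2$. This function is $C^1$ with Laplacian $1(\xi>\mu)$, and
\[
h(z)\leq|z|^2/2-b-\min\{(\xi-\mu/2)^2,\ \mu^2/4\}.
\]
Hence $\max\{h(z),h(-z)\}\in\mathcal U_\sigma$, and $\kappa(\sigma)^2\leq2(1-2\sigma)$.

For strictness, let $\sigma>0$. For $\xi\leq\mu$ put $g=\re[\{w/(w+\mu/20)\}^2]$, where $w=\mu-z$. For $\xi>\mu$ put
\[
g(\xi,\eta)=g(\mu,\eta)+g_\xi(\mu,\eta)\tanh(\xi-\mu).
\]
Then $g$ is bounded and $C^1$, is harmonic for $\xi<\mu$, and has bounded Laplacian for $\xi>\mu$. It is nonnegative on $\mathbb R$, vanishes on $[\mu,\infty)$, and exceeds $1/2$ for $\xi\leq3\mu/4$. For small $\delta>0$, the function $h_\delta=h-\delta g$ is therefore subharmonic and satisfies \eqref{eq:obstacles} with $b$ replaced by $b+\delta/2$. If $\lambda<1$ is close to one, then $\lambda^2\max\{h_\delta(z/\lambda),h_\delta(-z/\lambda)\}\in\mathcal U_\sigma$. Thus $\kappa(\sigma)\leq\lambda\mu<\mu$.

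\emph{Lower bounds.} For $\mu>0$, write $z=\mu\sin(\alpha+i\beta)$ with $|\alpha|\leq\pi/2$, and define
\[
H_\mu(z)=\frac{\mu^2}{4}\{2|\alpha|+\sin(2|\alpha|)\cosh(2\beta)-\pi\}.
\]
For $0<\alpha<\pi/2$ this is the harmonic function $\re\int_\mu^z(\mu^2-w^2)^{1/2}dw$. It vanishes on $[\mu,\infty)$ and is negative on $[0,\mu)$. We have $|z|^2=\mu^2(\cosh2\beta-\cos2\alpha)/2$, and $t+\sin t+\cos t\leq1+\pi/2$ on $[0,\pi]$. Consequently,
\begin{equation}
\label{eq:weber}
H_\mu(z)\leq|z|^2/2-\pi\mu^2/8,\quad\text{with equality when }\alpha=\pi/4.
\end{equation}
Take $\mu^2=8b/\pi$ and $u\in\mathcal U_\sigma$. In the strip $\pi/4<\alpha<\pi/2$, the function $u-H_\mu$ is subharmonic, nonpositive on the boundary and at most $Ce^{2|\beta|}$. By (T1), $u\leq H_\mu<0$ on the real interval $(2^{-1/2}\mu,\mu)$. Hence $\kappa(\sigma)^2\geq8b/\pi$, which completes \eqref{eq:kappa-bounds}.

Next let $y=\{2(1-\sigma)\}^{1/2}$. The harmonic function $\{\eta^2+\sigma-(y-\xi)^2\}/2$ equals the first bound in \eqref{eq:obstacles} on $\xi=y/2$ and the second on $\xi=y$. By (T1) it majorizes $u$ between these lines. If $\sigma<1/3$, it follows that $u<0$ on the nonempty interval $(y/2,y-\sigma^{1/2})$, so $\kappa(\sigma)\geq y-\sigma^{1/2}$. With the upper bound, this gives $\kappa(0)^2=2$ and the limit at zero.

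\emph{The limit at $1/2$.} For $T>1$, define in the first quadrant
\[
u_T(z)=\re\int_1^zT\Big(\frac{1-w^2}{T^2+w^2}\Big)^{1/2}dw,
\]
with the principal root, and extend $u_T$ evenly across both axes. The integrand has argument in $(-\pi/2,0)$, so both partial derivatives of $u_T$ are nonnegative in the quadrant and the extension is subharmonic. On $\mathbb R$ it is nonpositive, and it vanishes for $|\xi|\geq1$.

Fix a small $\delta>0$. For $|z|\leq\delta T$, comparison of the integrands gives $u_T\leq H_1+C\delta^2(1+|z|^2)$, where $C$ is absolute. The integrand also differs from the derivative of $-iT(T^2+w^2)^{1/2}$ by at most $CT(1+|w|)^{-1}|T^2-|w|^2|^{-1/2}$. Integration along rays gives, for all $z$,
\[
u_T(z)\leq T|\im(T^2+z^2)^{1/2}|+C\log T\leq\min\{|z|^2/2,\ T|\eta|\}+C\log T.
\]
For the last step, write $(T^2+z^2)^{1/2}=x_1+ix_2$; then $|z|^4=(x_1^2+x_2^2-T^2)^2+4T^2x_2^2$ and $|x_2|\leq|\eta|$. Using this bound for $|z|>\delta T$ and \eqref{eq:weber} otherwise, we can fix $T$ so large that
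\[
u_T(z)\leq(1+C\delta^2)|z|^2/2-\pi/8+C\delta^2\qquad(z\in\mathbb C).
\]
Put $\mu^2=b(1+C\delta^2)/(\pi/8-C\delta^2)$ and $u(z)=\mu^2u_T(z/\mu)/(1+C\delta^2)$. This function satisfies the first and third constraints in \eqref{eq:obstacles}. It is at most $\eta^2/2+\mu^2(T^2/2+C\log T)$, so the second constraint holds once $b$ is small. Letting $b\to0$ and then $\delta\to0$ proves the limit. \qed

\subsection{Least favourable priors}

Let $m=\lfloor p/2\rfloor$, fix $\varepsilon\in(0,1)$, and put $\vartheta=(1-\varepsilon)s/m$. Choose $A=A_p\to\infty$ so slowly that
\begin{equation}
\label{eq:A}
A^2=o(s),\qquad A^2=o(L),\qquad A^4s^2L^2=o(n),
\end{equation}
and let $a=AL^{1/2}$. For a probability measure $G$ on $[-a,a]$, define
\[
q_G=(1-\vartheta)\phi+\vartheta\,G*\phi,\qquad \check q_G(y)=q_G(-y),\qquad \Delta(G)=\int\frac{(q_G-\check q_G)^2}{q_G+\check q_G}.
\]

\begin{lemma}[Indistinguishable signs]
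\label{lem:prior}
Under Assumption~\ref{ass:regime}, there are measures $G=G_p$ such that $m\Delta(G)\to0$ and $\int x\,dG\geq\{\kappa(\sigma)-o(1)\}L^{1/2}$.
\end{lemma}

\begin{proof}
Let $\Lambda=sL$. The functional $\int x\,dG-\Lambda\Delta(G)/(4\vartheta)$ is weakly continuous. Let $G$ maximize it, with value $V$. The choice $G=\delta_0$ shows that $0\leq V\leq a$. Hence $\int x\,dG\geq V$ and $m\Delta(G)\leq4m\vartheta a/\Lambda\to0$. It remains to show that $\mu\geq\kappa(\sigma)$ whenever $V/L^{1/2}\to\mu<\infty$ along a subsequence.

Put $r=(q_G-\check q_G)/(q_G+\check q_G)$, $\psi=\Lambda r$ and $f(x)=E\psi(x+Z)$; all three functions are odd. The integrand of $\Delta$ is homogeneous of degree one in $(q_G,\check q_G)$, with bounded partial derivatives $2r-r^2$ and $-2r-r^2$. Differentiating from $G$ towards $\delta_x$ and towards $\delta_{-x}$ therefore gives
\begin{equation}
\label{eq:foc}
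|x-f(x)|+\frac{(1-\vartheta)E\psi(Z)^2+\vartheta E\psi(x+Z)^2}{2\Lambda\vartheta}\leq V\qquad(|x|\leq a).
\end{equation}
In particular, $E\psi(Z)^2\leq p^{-2b+o(1)}$ and $E\psi(x+Z)^2\leq p^{\sigma+o(1)}$. For real $x$ and complex $w$,
\[
|f(x+w)|^2=|E\{\psi(x+Z)e^{wZ-w^2/2}\}|^2\leq e^{|w|^2}E\psi(x+Z)^2.
\]
Thus $u_p(z)=L^{-1}\log|f(L^{1/2}z)|$ satisfies the first bound in \eqref{eq:obstacles} up to $o(1)$ everywhere, and the second up to $o(1)$ for $|\xi|\leq A$.

By \eqref{eq:foc}, $u_p\leq o(1)$ on $[-A,A]$. Also $u_p\leq1$ when $|\xi|\leq A$ and $|\eta|\leq1$. The maximum principle on the two halves of this rectangle gives
\[
u_p(z)\leq|\eta|+\frac{\cosh\xi\cos\eta}{\cosh A\cos1}+o(1).
\]
For fixed real $|\xi|>\mu$, \eqref{eq:foc} also gives $u_p(\xi)\geq0$ for all large $p$.

By (T2), a further subsequence converges to a subharmonic $u$ with $u(\xi)\geq0$ for $|\xi|>\mu$. Continuous majorants pass to the limit almost everywhere, and then everywhere by the submean inequality. Hence $u$ satisfies the first two constraints in \eqref{eq:obstacles}, and $u\leq|\eta|$ near $\mathbb R$. Therefore $u\in\mathcal U_\sigma$ and $u(\xi)=0$ for $|\xi|>\mu$, so $\mu\geq\kappa(\sigma)$.
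\end{proof}

\subsection{Proof of Proposition~\ref{prop:rule}}

\emph{A weight with strict inequalities.} Choose $\mu<\kappa(\sigma)+\varepsilon/2$ and $u\in\mathcal U_\sigma$ vanishing for real $|\xi|\geq\mu$. By averaging, assume that $u$ is even in $\eta$. By (T1), $u\leq\sigma^{1/2}|\eta|$ for $|\eta|\leq\sigma^{1/2}$. Together with \eqref{eq:obstacles}, this gives $u\leq\lambda\eta^2/2+\sigma/(2\lambda)$ for every $\lambda>1$.

Take $1<\theta<\lambda$ and a smooth even density $k$ supported in $[-\delta,\delta]$, and put
\[
U(z)=\theta\int u\Big(\frac{z-t}{\lambda}\Big)k(t)\,dt+\delta|\eta|,\qquad \mu_1=\lambda\mu+\delta,\qquad \mu_2=\mu_1+2\delta.
\]
The function $U$ is subharmonic. With $\lambda$ close to one and then $\delta$ small, we have $\mu_2<\kappa(\sigma)+\varepsilon$ and, for some $\gamma_0\in(0,\sigma/2)$,
\begin{equation}
\label{eq:U}
U\leq(1-\gamma_0)\frac{|z|^2}{2}-b-\gamma_0,\qquad U\leq(1-\gamma_0)\frac{\eta^2}{2}+\frac\sigma2-\gamma_0.
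\end{equation}
Moreover, $U\leq C|\eta|$ in a strip around $\mathbb R$. Fix $c=\gamma_0^{1/2}/2$ and $\mu_3>\max(\mu_2,3+2/c)$.

We also need a lower bound on $U$. The convolution of a subharmonic function along horizontal lines with a bounded compactly supported kernel is continuous. This follows from the Riesz decomposition, because it holds for $\log|z|$. Thus $U_0=U-\delta|\eta|$ and $\partial_\xi^2U_0$ are continuous. Subharmonicity gives $\partial_\eta^2U_0\geq-C$ on compact sets, so that $U_0+C\eta^2/2$ is convex and even in $\eta$ there. Since $U_0(\xi)=0$ for $|\xi|\geq\mu_1$, there is $\eta_0\in(0,\delta/2)$ such that
\begin{equation}
\label{eq:U-lower}
U\geq\delta|\eta|/2\quad\text{on}\quad\Omega=\{\mu_1\leq|\xi|\leq\mu_3+2\delta,\ |\eta|\leq\eta_0\}.
\end{equation}

\emph{An entire function.} For $t>0$, let $F_t(z)=\Phi\{cL^{1/2}(z-t)\}+\Phi\{-cL^{1/2}(z+t)\}$. From $|\Phi(x+iy)|\leq e^{y^2/2}\Phi(x)$ we obtain
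\begin{equation}
\label{eq:ramp}
|F_t|\leq2e^{Lc^2\{\eta^2-(t-|\xi|)_+^2\}/2},\qquad |1-F_t|\leq2e^{Lc^2\{\eta^2-(|\xi|-t)_+^2\}/2}.
\end{equation}
Hence $P=F_{\mu_2}-F_{\mu_3}$ satisfies $|P|\leq4e^{Lc^2(\eta^2-d^2)/2}$, where $d$ is the distance from $|\xi|$ to $[\mu_2,\mu_3]$. Let $0\leq\chi\leq1$ be smooth, supported in $\Omega$, and equal to one on $\{d\leq\delta,\ |\eta|\leq\eta_0/2\}$. By \eqref{eq:U-lower}, $|P|\leq4e^{LU}$ on $\Omega$. On the support of $\bar\partial\chi$ we have $|P|\leq4e^{L(U-\gamma_1)}$, where $\gamma_1=\min(\delta\eta_0/8,\ c^2\delta^2/2)$.

By (T3), there is $v$ with $\bar\partial v=P\bar\partial\chi$ and
\[
\int|v|^2e^{-2LU}(1+|z|^2)^{-2}\leq Cp^{-2\gamma_1}.
\]
Then $F=\chi P-v$ is entire and has bounded norm in the same weighted space. Apply the submean inequality on discs of radius $1/L$ to $|F|^2$ and to $|F-P|^2=|(\chi-1)P-v|^2$. This gives
\begin{align}
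|F(z)|&\leq CL(1+|z|^2)\exp\Big\{L\sup_{|w-z|\leq1/L}U(w)\Big\}&&(z\in\mathbb C),\label{eq:F-global}\\
|F(z)-P(z)|&\leq CL(1+|z|^2)p^{-\gamma_1}&&(|\eta|\leq1/L).\label{eq:F-real}
\end{align}
With $x=L^{1/2}z$, define
\[
f_0(x)=xF_{\mu_2}(z),\qquad f_1(x)=x\{F(z)-P(z)\}\{1-F_{\mu_3}(z)\}.
\]

\emph{The rule.} Put $c'=c(1-c^2)^{-1/2}$, $\tau=\mu_2L^{1/2}$ and $h(y)=\Phi\{c'(y-\tau)\}+\Phi\{-c'(y+\tau)\}$, and let $\psi_0(y)=yh(y)-h'(y)$. Stein's identity gives $E\psi_0(x+Z)=f_0(x)$. Also $|\psi_0(y)-y|\leq\tau+C$, which gives (i) with room to spare.

By \eqref{eq:U}, \eqref{eq:ramp} and \eqref{eq:F-global}, for large $p$,
\[
L^{-1}\log|f_1(L^{1/2}z)|\leq(1-\gamma_0/2)\frac{\eta^2}{2}+\frac{\sigma-\gamma_0}{2}-\frac{c^2}{4}(|\xi|-\mu_3)_+^2.
\]
We may therefore define $\psi_1(y)=Ef_1(y+iZ)$, and
\[
|\psi_1(y)|\leq Cp^{(\sigma-\gamma_0)/2}\exp\{-c^2(|y|-\mu_3L^{1/2})_+^2/4\}.
\]
This gives (iii) for any $\gamma<\gamma_0$, with $K_0=\mu_3+2/c$. If $Z'$ is an independent copy of $Z$, the mean value property gives $E\psi_1(x+Z)=Ef_1(x+Z+iZ')=f_1(x)$. Differentiation yields $E\{\psi_1(x+Z)\mathrm{He}_j(Z)\}=f_1^{(j)}(x)$ for the Hermite polynomials $\mathrm{He}_j$. By \eqref{eq:ramp} and \eqref{eq:F-real}, $|f_1|\leq p^{-\gamma_1+o(1)}$ on the strip $|\im x|\leq L^{-1/2}$. Cauchy's estimates now give (iv) for any $\gamma<\gamma_1$.

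For (ii), observe that
\[
f_0+f_1=x\{F(1-F_{\mu_3})+F_{\mu_3}+PF_{\mu_3}\}.
\]
Our choices of $c$ and $\mu_3$ give $|F_{\mu_3}|+|PF_{\mu_3}|\leq10e^{L(|z|^2/4-2)}$. The remaining term is controlled by \eqref{eq:F-global} and the first bound in \eqref{eq:U}. Hence
\[
L^{-1}\log|(f_0+f_1)(L^{1/2}z)|\leq(1-\gamma_0/2)|z|^2/2-b-\gamma_0/2,
\]
and (T4) gives $E|(\psi_0+\psi_1)(Z)|^2\leq Cp^{-2b-\gamma_0}$. This is the variance bound in (ii). Replacing $\psi_1$ by its real part preserves all these estimates.

Finally, let $I=[-KL^{1/2},KL^{1/2}]$, and let $Q$ be the projection of $\psi_0+\psi_1$ onto polynomials of degree at most $J$ in $L^2(I,\phi)$. The Gram matrix of the monomials converges to a nonsingular limit, so the coefficients of $Q$ are $O(p^{-b})$ and $\sup_I|Q|\to0$. Subtracting $Q1_I$ from $\psi_0$ gives the moment conditions in (ii). It preserves (i) and does not increase $E\psi(Z)^2$. \qed

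\section{Proofs for the covariance model}

We say that an event has high probability if its complement has probability $O(p^{-10})$, uniformly over the class considered. We use the following standard bound \citep[Section~4.7]{Vershynin2018}. If $\|\Sigma\|\leq M$, $D$ is fixed and $|I|+L\leq n$, then
\begin{equation}
\label{eq:concentration}
P\big[\|(S-\Sigma)_{II}\|>C_{M,D}\{(|I|+L)/n\}^{1/2}\big]\leq2p^{-D}.
\end{equation}

\subsection{Lower bound in Theorem~\ref{thm:main}}

Take $G$ from Lemma~\ref{lem:prior}. Let $\omega_1,\ldots,\omega_m$ be uniform signs, and let $V_{ij}$ $(i,j\leq m)$ have law $(1-\vartheta)\delta_0+\vartheta G$, all independent. Put $\Theta_{ij}=\omega_iV_{ij}$. Obtain $\Theta^\circ$ by setting to zero every row and every column of $\Theta$ that has more than $s$ nonzero entries. Let
\[
B=(1-\varepsilon)n^{-1/2}\Theta^\circ,\qquad \Sigma=\begin{pmatrix}I_m&B\\B^T&I_m\end{pmatrix},
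\]
with one further independent coordinate if $p$ is odd. By \eqref{eq:A}, $\|B\|\leq\delta=sa/n^{1/2}\to0$. Hence $\Sigma/(1+\delta)\in\mathcal G_{p,s}$. This known rescaling changes the risk by a factor $1+o(1)$, so we work with $\Sigma$.

We first show that the laws of $X$ given $\omega_1=1$ and given $\omega_1=-1$ are at total variation distance $o(1)$. Let $\Theta_{-1}$ consist of the rows $2,\ldots,m$. Let $\mathcal E$ be the event that the first row $\Theta_1$ has at most $s$ nonzero entries, none of them in a column where $\Theta_{-1}$ has $s$ or more. The binomial Chernoff bound gives $P(\mathcal E^c)\leq(s+1)e^{-\varepsilon^2s/2}\to0$.

On $\mathcal E$, the first row is not trimmed and does not affect the trimming of the others. The covariance of the coordinates $2,\ldots,p$ then equals a matrix $\Gamma\succeq(1-\delta)I$ determined by $\Theta_{-1}$ alone. Let $\beta\in\mathbb R^{p-1}$ be $(1-\varepsilon)n^{-1/2}\Theta_1$, padded with zeros. Given $X_1$, the other columns equal $X_1\beta^T$ plus a matrix with independent $N(0,\Gamma-\beta\beta^T)$ rows.

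Consider the modified experiment in which these rows are $N(0,\Gamma)$, both on and off $\mathcal E$. On $\mathcal E$, the Kullback--Leibler divergence between the two experiments is at most $Cn\|\beta\|_2^4\leq Cs^2a^4/n\to0$. It therefore suffices to treat the modified experiment. Given $X_1$ and $\Gamma$, which are independent of $\Theta_1$, a sufficient statistic for $\Theta_1$ has law $N(\|X_1\|_2\beta,\Gamma)$.

With probability tending to one, $t=(1-\varepsilon)\|X_1\|_2/n^{1/2}$ satisfies $t^2\leq1-\delta$. The sufficient statistic can then be simulated from $Y\sim N(\Theta_1,I_m)$ by padding $tY$ with zeros and adding independent Gaussian noise. Given $\omega_1$, the coordinates of $Y$ are independent with density $q_G$ or $\check q_G$. Since $\int(q_G^{1/2}-\check q_G^{1/2})^2\leq\Delta(G)$, the two laws of $Y$ are within $\{m\Delta(G)\}^{1/2}\to0$ in total variation. This proves the claim.

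Let $W_i=\sum_j\Theta^\circ_{ij}$ and $w=(1-\varepsilon)s\int x\,dG$. The sum $\sum_jV_{1j}$ has mean $w$ and variance at most $sa^2=o(w^2)$. Hence $W_1=\omega_1w+o_P(w)$. For any statistic $T$, let $\overline T$ be its truncation to $[-w,w]$. Then
\[
E(T-W_1)^2\geq E(\overline T-\omega_1w)^2-o(w^2)\geq w^2-2w|E(\omega_1\overline T)|-o(w^2)=\{1-o(1)\}w^2,
\]
uniformly in $T$. By symmetry the same holds for every $W_i$. Applying the off-diagonal block of $\widehat\Sigma-\Sigma$ to the unit vector $m^{-1/2}(1,\ldots,1)^T$ gives
\[
E\|\widehat\Sigma-\Sigma\|^2\geq\frac{(1-\varepsilon)^2}{nm}\sum_{i=1}^m\inf_TE(T-W_i)^2\geq\{(1-\varepsilon)^4\kappa(\sigma)^2-o(1)\}\frac{s^2L}{n}.
\]
Letting $\varepsilon\to0$ proves the lower bound. \qed

\subsection{A norm bound for transformed correlations}

In this subsection the data have a correlation matrix $R$ with spectrum in $[1/M_1,M_1]$, and $T_{ij}=n^{1/2}(r_{ij}-R_{ij})$, where $r_{ij}$ is the sample correlation. By scale invariance we take all variances equal to one. Fix $K,K'$ and $\epsilon>0$, and suppose that $n\geq p^{3\epsilon}$. Let $g_{ij}=g_{ji}$ be functions supported in $[-KL^{1/2},KL^{1/2}]$ such that $g_{ij}=0$ unless $i\neq j$ and $|R_{ij}|\leq K'(L/n)^{1/2}$. With $v_{ij}=Eg_{ij}(Z)^2$, assume that
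\begin{equation}
\label{eq:g}
E\{g_{ij}(Z)Z^k\}=0\quad(0\leq k\leq J),\qquad |g_{ij}|\leq B,\qquad \max_i\sum_jv_{ij}\leq B^2.
\end{equation}
Put $\zeta=p^{-\epsilon}$, and call $i$ and $k$ linked if $|R_{ik}|>\zeta$. Since $\sum_kR_{ik}^2\leq M_1^2$, each index has at most $M_1^2p^{2\epsilon}$ links. The clusters of an index set $V$ are its connected components under the links within $V$.

\begin{lemma}[Conditional law of one correlation]
\label{lem:conditional}
Let $V$ have bounded size, and let $\mathcal F$ be a set of pairs from $V$. Suppose that $e=\{i,j\}\in\mathcal F$ joins two distinct clusters and that no other pair in $\mathcal F$ joins the same two clusters. For each fixed $D$, there is a random element $U^0$ determining $(T_f)_{f\in\mathcal F\setminus\{e\}}$ such that, with probability $1-O(p^{-D})$,
\[
|E\{g_e(T_e)\mid U^0\}|\leq CB(K^2L\zeta)^{(J+1)/2},\qquad E\{g_e(T_e)^2\mid U^0\}\leq Cv_e.
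\]
\end{lemma}

\begin{proof}
We may assume that $g_e\neq0$. Restrict all matrices to $V$ and put $U=n^{1/2}(S-R)$. By the Wishart formula, its log density is, up to a constant,
\[
\frac{n-|V|-1}{2}\log\det(I+n^{-1/2}R^{-1}U)-\frac{n^{1/2}}{2}\tr(R^{-1}U)=-\frac12Q(U,U)+O\{n^{-1/2}(1+\|U\|^3)\},
\]
where $Q(U,U')=\tr(R^{-1}UR^{-1}U')/2$. The left side is holomorphic, and the expansion is valid, for complex $U$ with $\|U\|=o(n^{1/2})$.

Let $\mathcal F'$ consist of $\mathcal F$ and the diagonal positions. For $f=\{k,l\}\in\mathcal F'$, put $N_f=R(e_ke_l^T+e_le_k^T)R$, where $e_k$ is a coordinate vector. Then $Q(U,N_f)=U_f$. The Gram matrix $H=\{Q(N_f,N_{f'})\}$ has a bounded inverse, because $Q$ is uniformly equivalent to the Euclidean inner product. Its row $e$ has entries $R_{ik}R_{jl}+R_{il}R_{jk}$. By the cluster assumption, this row differs by $O(\zeta)$ from the coordinate vector of $e$. The same is then true of row $e$ of $H^{-1}$. Therefore $N=\sum_f(H^{-1})_{ef}N_f$ is bounded and satisfies
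\[
N_{ij}=1,\qquad N_{kl}=0\ \ (\{k,l\}\in\mathcal F'\setminus\{e\}),\qquad Q(U,N)=U_{ij}+O(\zeta\|U\|).
\]

Write $U=U^0+tN$ with $t=U_{ij}$. Then $U^0$ determines the diagonal of $S$ and every $T_f$ with $f\in\mathcal F\setminus\{e\}$. By \eqref{eq:concentration}, $\|U^0\|\leq CL^{1/2}$ with probability $1-O(p^{-D})$. On this event $d=(S_{ii}S_{jj})^{1/2}=1+O\{(L/n)^{1/2}\}$, and
\[
t=dT_e+n^{1/2}R_{ij}(d-1)=dT_e+O(Ln^{-1/2}).
\]
Substitute this into the log density, using $Q(U^0,N)=O(\zeta L^{1/2})$, $Q(N,N)=1+O(\zeta)$ and $n^{-1/2}\leq\zeta^{3/2}$. For $|y|\leq\zeta^{-1/2}$, the conditional density of $T_e$ takes the form $c_0\phi(y)e^{\varrho(y)}$, where $\varrho$ is holomorphic and bounded by a constant on the disc of radius $\zeta^{-1/2}$. Since a density has total mass one, $c_0\leq C$. This gives the second assertion.

By Cauchy's estimates, $e^{\varrho}$ differs from its Taylor polynomial of degree $J$ by at most $C(K^2L\zeta)^{(J+1)/2}$ on the support of $g_e$. The polynomial contributes nothing by \eqref{eq:g}, which proves the first assertion.
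\end{proof}

\begin{lemma}[Spectral norm]
\label{lem:norm}
If $J$ is sufficiently large in terms of $\epsilon$, then the matrix $\mathbf G=\{g_{ij}(T_{ij})\}$ satisfies $\|\mathbf G\|\leq Bp^{3\epsilon}$ with high probability.
\end{lemma}

\begin{proof}
Fix an integer $q\geq6/\epsilon$, and expand $E\tr\mathbf G^{2q}$ over closed walks of length $2q$. Classify the walks by the pattern of coincidences and links among their indices. The number of classes depends only on $q$. We apply Lemma~\ref{lem:conditional} with $D=2q$ and $J\geq6q/\epsilon$, taking $V$ to be the set of indices visited.

If two distinct clusters are joined by exactly one step, the first assertion of that lemma bounds the expectation of the walk by $CB^{2q}p^{-2q}$. All such walks together contribute at most $CB^{2q}$.

In any other class, let $h$ be the number of clusters. The walk connects them, so we may choose a spanning tree on the clusters and two steps of the walk for each tree edge. Bound each such pair by $|g_eg_{e'}|\leq(g_e^2+g_{e'}^2)/2$, and bound the remaining factors by $B$. This leaves an average of terms $B^{2q-2(h-1)}\prod_{e\in\mathcal F}g_e(T_e)^2$, where $\mathcal F$ contains one step for each tree edge. Repeated use of the second assertion of Lemma~\ref{lem:conditional} bounds the expectation of such a term by
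\[
CB^{2q-2(h-1)}\prod_{e\in\mathcal F}v_e+CB^{2q}p^{-2q}.
\]
The set $\mathcal F$, together with a spanning tree of links in each cluster, is a spanning tree of $V$. Sum over the indices from its leaves to its root. Each member of $\mathcal F$ contributes at most $B^2$, each link at most $M_1^2p^{2\epsilon}$, and the root $p$.

Hence $E\tr\mathbf G^{2q}\leq CB^{2q}p^{1+4q\epsilon}$. Markov's inequality gives $P(\|\mathbf G\|>Bp^{3\epsilon})\leq Cp^{1-2q\epsilon}=O(p^{-10})$.
\end{proof}

\subsection{Upper bound in Theorem~\ref{thm:main}}
\label{app:upper}

For both estimators below, each entry of $n^{1/2}(\widehat\Sigma-\Sigma)$ has fourth moment $O(p^4)$. Thus $n^2E\|\widehat\Sigma-\Sigma\|^4=O(p^8)$. By the Cauchy--Schwarz inequality, an event of probability $O(p^{-10})$ contributes $o(1/n)$ to the risk, so it suffices to bound the loss with high probability. We use repeatedly that the norm of a symmetric matrix is at most its largest absolute row sum.

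\emph{The case $\sigma>0$.} Consider \eqref{eq:estimator}. The correlation matrix $R$ of $\Sigma+\varepsilon I$ has the same off-diagonal zeros as $\Sigma$, and its spectrum lies in $[1/M_1,M_1]$ for some $M_1=M_1(M,\varepsilon)$. Apply \eqref{eq:concentration} to the standardized data, first for pairs and then for the support of each row. For a suitable $K\geq2$, with high probability,
\begin{equation}
\label{eq:good}
\max_{i,j}|T_{ij}|\leq KL^{1/2},\qquad \max_i\sum_{j:R_{ij}\neq0}|T_{ij}|\leq C\{s(s+L)\}^{1/2}=o(sL^{1/2}).
\end{equation}
Take $\gamma$ and $K_0$ from Proposition~\ref{prop:rule}, and put $\epsilon=\gamma/12$ and $K'=K+K_0$. Then $n\geq s^2\geq p^{3\epsilon}$ for large $p$. Choose $J$ as in Lemma~\ref{lem:norm}, and let $I=[-KL^{1/2},KL^{1/2}]$.

Let $\widehat R$ have unit diagonal and off-diagonal entries $n^{-1/2}\psi(n^{1/2}r_{ij})$, and put $x_{ij}=n^{1/2}R_{ij}$. For $i\neq j$, define $g_{ij}$ as follows.
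\begin{enumerate}
\item[(a)] If $x_{ij}=0$, let $g_{ij}=\psi1_I$.
\item[(b)] If $0<|x_{ij}|\leq K'L^{1/2}$, let $g_{ij}(t)=\{\psi_1(x_{ij}+t)-Q_{ij}(t)\}1_I(t)$, where $Q_{ij}$ is the projection of $\psi_1(x_{ij}+\cdot)$ onto polynomials of degree at most $J$ in $L^2(I,\phi)$.
\item[(c)] If $|x_{ij}|>K'L^{1/2}$, let $g_{ij}=0$.
\end{enumerate}
In (b), restriction to $I$ changes the moments in Proposition~\ref{prop:rule}(iv) by at most $s^{1/2}p^{-K^2/2+o(1)}$. Hence $\sup_I|Q_{ij}|\leq1$ for large $p$. In (c), Proposition~\ref{prop:rule}(iii) gives $|\psi_1(x_{ij}+t)|\leq1$ on $I$.

Conditions \eqref{eq:g} hold with $B=Csp^{-\gamma/2}$, by Proposition~\ref{prop:rule}(ii) and (iii). Lemma~\ref{lem:norm} therefore gives $\|\mathbf G\|\leq Csp^{-\gamma/4}$ with high probability. On the event \eqref{eq:good}, the matrix $n^{1/2}(\widehat R-R)-\mathbf G$ vanishes on the diagonal and wherever $R_{ij}=0$. By Proposition~\ref{prop:rule}(i), its other entries are at most $|T_{ij}|+\{\kappa(\sigma)+\varepsilon\}L^{1/2}+1$ in absolute value. Consequently,
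\[
\|\widehat R-R\|\leq\{\kappa(\sigma)+\varepsilon+o(1)\}s(L/n)^{1/2}.
\]
Finally, $\max_i|\widetilde S_{ii}-\Sigma_{ii}-\varepsilon|\leq C(L/n)^{1/2}$ with high probability. Hence
\[
\|\widehat\Sigma-\Sigma\|\leq(1+2\varepsilon)\|\widehat R-R\|+C(L/n)^{1/2}.
\]
This gives the risk bound stated in Section~\ref{sec:estimator}, and $\varepsilon$ is arbitrary.

\emph{The case $\sigma=0$.} Keep the diagonal of $S$, and put $\widehat\Sigma_{ij}=S_{ij}1(n^{1/2}|S_{ij}|>t)$ for $i\neq j$, where $t=(1+\varepsilon)^2(2L)^{1/2}$. We have $|\widehat\Sigma_{ij}-\Sigma_{ij}|\leq tn^{-1/2}+|S_{ij}-\Sigma_{ij}|$. By \eqref{eq:concentration}, with high probability the diagonal and nonzero entries contribute at most $n^{-1/2}[st+C\{s(s+L)\}^{1/2}]$ to each absolute row sum.

Now fix a row $i$ with $\Sigma_{ii}>0$. The variables $Z_j=X_i^TX_j/\|X_i\|_2$, over the indices $j$ with $\Sigma_{ij}=0$, are centred Gaussian with covariances $\Sigma_{jl}$. With high probability $\max_i\|X_i\|_2\leq(1+\varepsilon)n^{1/2}$, and a retained zero entry then requires $Z_j^2>2(1+\varepsilon)^2L$.

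Fix an integer $k>12/\varepsilon$. Each index has covariance larger than $\varepsilon/k$ in absolute value with at most $M^2k^2/\varepsilon^2$ others. Every set of at least $k(1+M^2k^2/\varepsilon^2)$ indices therefore contains $k$ whose covariance matrix is at most $(1+\varepsilon)I$. The probability that such a set is retained in some row is at most
\[
p^{k+1}P\{\chi^2_k>2k(1+\varepsilon)L\}+O(p^{-10})=O(p^{-10}).
\]
Thus each row retains a bounded number of zero entries, each of size $O\{(L/n)^{1/2}\}$. Since $s\to\infty$, we obtain $\|\widehat\Sigma-\Sigma\|\leq\{1+o(1)\}stn^{-1/2}$ with high probability. Letting $\varepsilon\to0$ gives the constant $2=\kappa(0)^2$. \qed

\subsection{Proof of Corollary~\ref{cor:threshold}}

Fix $\varepsilon\in(0,1)$ and put $t_0=(1-\varepsilon)\{2(1-2\sigma)L\}^{1/2}$. If $t\leq t_0$, take $\Sigma=I$. The squared spectral norm is at least the squared length of the first row, and $|\rho(y)|\geq1$ for $|y|\geq t_0+1$. Hence $n$ times the risk is at least
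\[
(p-1)P(n^{1/2}|S_{12}|\geq t_0+1)\geq p^{1-(1-\varepsilon)^2(1-2\sigma)+o(1)},
\]
which is of larger order than $s^2L$.

If $t>t_0$, let $x=(1-\varepsilon)t_0$, and let $I_1$ and $I_2$ be disjoint index sets of size $s$. Start from the identity, put $xn^{-1/2}$ in the positions $I_1\times I_2$ and $I_2\times I_1$, and divide by $1+sxn^{-1/2}=1+o(1)$. The resulting matrix lies in $\mathcal G_{p,s}$. For $(i,j)\in I_1\times I_2$,
\[
E|\rho(n^{1/2}S_{ij})|\leq E\{n^{1/2}|S_{ij}|1(n^{1/2}|S_{ij}|>t_0)\}=o(1).
\]
Test $\widehat\Sigma-\Sigma$ against the normalized indicator vectors of $I_1$ and $I_2$. By Jensen's inequality, the risk is at least $\{1-o(1)\}s^2x^2/n$.

Letting $\varepsilon\to0$ proves the lower bound. For $\sigma>0$ it exceeds the minimax constant by \eqref{eq:kappa-bounds}. For $\sigma=0$, the hard-threshold estimator of Appendix~\ref{app:upper} is asymptotically minimax when $\varepsilon$ tends to zero sufficiently slowly. \qed

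\begin{thebibliography}{99}

\bibitem[Abramovich et~al.(2006)]{Abramovich2006}
Abramovich, F., Y.~Benjamini, D.~L. Donoho, and I.~M. Johnstone (2006). Adapting to unknown sparsity by controlling the false discovery rate. \emph{Ann. Statist.} 34, 584--653.

\bibitem[Bargmann(1961)]{Bargmann1961}
Bargmann, V. (1961). On a Hilbert space of analytic functions and an associated integral transform, Part I. \emph{Comm. Pure Appl. Math.} 14, 187--214.

\bibitem[Bickel and Levina(2008)]{Bickel2008}
Bickel, P.~J. and E.~Levina (2008). Covariance regularization by thresholding. \emph{Ann. Statist.} 36, 2577--2604.

\bibitem[Cai and Liu(2011)]{CaiLiu2011}
Cai, T.~T. and W.~Liu (2011). Adaptive thresholding for sparse covariance matrix estimation. \emph{J. Amer. Statist. Assoc.} 106, 672--684.

\bibitem[Cai and Low(2011)]{CaiLow2011}
Cai, T.~T. and M.~G. Low (2011). Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. \emph{Ann. Statist.} 39, 1012--1041.

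\bibitem[Cai et~al.(2016)]{CaiRenZhou2016}
Cai, T.~T., Z.~Ren, and H.~H. Zhou (2016). Estimating structured high-dimensional covariance and precision matrices: optimal rates and adaptive estimation. \emph{Electron. J. Stat.} 10, 1--59.

\bibitem[Cai and Zhou(2012)]{CaiZhou2012}
Cai, T.~T. and H.~H. Zhou (2012). Optimal rates of convergence for sparse covariance matrix estimation. \emph{Ann. Statist.} 40, 2389--2420.

\bibitem[Cheng and Singer(2013)]{Cheng2013}
Cheng, X. and A.~Singer (2013). The spectrum of random inner-product kernel matrices. \emph{Random Matrices Theory Appl.} 2, 1350010.

\bibitem[Collier et~al.(2017)]{Collier2017}
Collier, O., L.~Comminges, and A.~B. Tsybakov (2017). Minimax estimation of linear and quadratic functionals on sparsity classes. \emph{Ann. Statist.} 45, 923--958.

\bibitem[Deshpande and Montanari(2016)]{Deshpande2016}
Deshpande, Y. and A.~Montanari (2016). Sparse PCA via covariance thresholding. \emph{J. Mach. Learn. Res.} 17(141), 1--41.

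\bibitem[Donoho and Johnstone(1994)]{Donoho1994}
Donoho, D.~L. and I.~M. Johnstone (1994). Minimax risk over $\ell_p$-balls for $\ell_q$-error. \emph{Probab. Theory Related Fields} 99, 277--303.

\bibitem[Donoho et~al.(1992)]{Donoho1992}
Donoho, D.~L., I.~M. Johnstone, J.~C. Hoch, and A.~S. Stern (1992). Maximum entropy and the nearly black object. \emph{J. Roy. Statist. Soc. B} 54, 41--81.

\bibitem[Donoho and Liu(1991)]{DonohoLiu1991}
Donoho, D.~L. and R.~C. Liu (1991). Geometrizing rates of convergence, II. \emph{Ann. Statist.} 19, 633--667.

\bibitem[El~Karoui(2008)]{ElKaroui2008}
El~Karoui, N. (2008). Operator norm consistent estimation of large-dimensional sparse covariance matrices. \emph{Ann. Statist.} 36, 2717--2756.

\bibitem[Fan and Montanari(2019)]{Fan2019}
Fan, Z. and A.~Montanari (2019). The spectral norm of random inner-product kernel matrices. \emph{Probab. Theory Related Fields} 173, 27--85.

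\bibitem[H\"ormander(1990a)]{HormanderA}
H\"ormander, L. (1990a). \emph{The Analysis of Linear Partial Differential Operators I} (2nd ed.). Springer.

\bibitem[H\"ormander(1990b)]{HormanderB}
H\"ormander, L. (1990b). \emph{An Introduction to Complex Analysis in Several Variables} (3r
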